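\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dP}{\mathbb P}
\newcommand{\dE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Self-avoiding walk at weak disorder]{Central limit theorems for the self-avoiding walk at weak disorder in dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{self-avoiding walk, random environment, percolation, connective constant, weak disorder, invariance principle, local limit theorem}
\subjclass[2020]{Primary: 82D60; Secondary: 60F17, 60K37, 82B41}

\begin{abstract}
We show that the self-avoiding walk on $\Z^d$ in an i.i.d.\ environment has a weak disorder phase for every $d\ge5$. In particular, on a percolation cluster with $p$ close to one, the quenched and annealed connective constants coincide, and the uniform open self-avoiding path converges to Brownian motion, in probability with respect to the cluster. We also factorise the quenched critical two-point function into two partition functions, one for each endpoint. The main new estimate is that the number of intersections of two independent self-avoiding walks has an exponential moment, which is false for simple random walks.
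\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The self-avoiding walk in a random environment is a model for a polymer chain among frozen impurities. Let $\mathcal S_n$ be the set of nearest-neighbour self-avoiding walks $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\Z^d$ with $\gamma_0=0$. We write $c_n=|\mathcal S_n|$ and $\mu=\lim_n c_n^{1/n}$, and $\bP_n$ denotes the uniform measure on $\mathcal S_n$. The environment is a family $(\xi_e)$ of i.i.d.\ random variables with law $\dP$, indexed by the edges of $\Z^d$, such that
\[
\xi_e\ge0,\qquad \dE[\xi_e]=1,\qquad \sigma^2:=\operatorname{Var}(\xi_e)<\infty .
\]
With $\xi(\gamma):=\prod_{e\in\gamma}\xi_e$, the partition function, its normalised version and the polymer measure are
\[
Z_n:=\sum_{\gamma\in\mathcal S_n}\xi(\gamma),\qquad W_n:=\frac{Z_n}{c_n},\qquad \bP_n^\xi(\gamma):=\frac{\xi(\gamma)}{Z_n}.
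\]
An edge is \emph{open} if $\xi_e>0$. On the event $\{0\leftrightarrow\infty\}$ that the open cluster of the origin is infinite, $\bP_n^\xi$ is defined for all $n$.

There are two standard examples. In a random potential, $\xi_e$ is proportional to $e^{\beta\omega_e}$. In bond percolation, $\xi_e=p^{-1}\one_{\{e\text{ open}\}}$ and $\sigma^2=p^{-1}-1$. In the second case $p^nZ_n$ counts the open self-avoiding paths of length $n$, and $\bP_n^\xi$ is uniform on them.

The basic question is whether $Z_n$ grows like its mean $c_n$. The physics prediction, see \cite{LDM91}, is that small disorder is relevant for $d<4$ and irrelevant for $d>4$. Lacoin \cite{La14a,La14b} formulated the question for percolation in terms of the quenched connective constant $\limsup_n(p^nZ_n)^{1/n}$. He proved that it is strictly smaller than the annealed constant $p\mu$ when $d=2$ and $p<1$, and when $d$ is large and $p$ is close to the percolation threshold. To our knowledge, equality has not been established on $\Z^d$ for any $d\ge2$ and any supercritical $p<1$.

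\subsection{Main results}
Our first theorem confirms the prediction for $d>4$.

\begin{theorem}\label{thm:weak}
Let $d\ge5$. There is $\sigma_0=\sigma_0(d)>0$ such that the following holds for $\sigma<\sigma_0$. The sequence $W_n$ converges in $L^2(\dP)$ to a limit $W_\infty$, and the events $\{W_\infty>0\}$ and $\{0\leftrightarrow\infty\}$ agree up to a null set. In particular,
\[
\limsup_{n\to\infty}Z_n^{1/n}=\mu\qquad\dP\text{-a.s. on }\{0\leftrightarrow\infty\}.
\]
\end{theorem}

For percolation with $p>(1+\sigma_0^2)^{-1}$, the quenched connective constant is therefore $p\mu$.

Next we consider the paths. Let $X^{(n)}\in C([0,1],\R^d)$ be the linear interpolation of $k/n\mapsto\gamma_k/\sqrt n$. Hara and Slade \cite{HS92a,HS92b} proved for $d\ge5$ that under $\bP_n$ it converges in law to a Brownian motion $\mathsf B$ whose covariance is a positive multiple of the identity. The environment changes neither this limit nor its diffusion constant.

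\begin{theorem}\label{thm:ivp}
Let $d\ge5$ and $\sigma<\sigma_0$. The law of $X^{(n)}$ under $\bP_n^\xi$ converges weakly to the law of $\mathsf B$, in $\dP(\,\cdot\mid0\leftrightarrow\infty)$-probability.
\end{theorem}

The environment remains visible when the endpoint is fixed. For a self-avoiding walk $\gamma$ with $|\gamma|$ steps, put $w(\gamma):=\mu^{-|\gamma|}$. The critical two-point function and its quenched version are
\[
G(x):=\sum_{\gamma:0\to x}w(\gamma),\qquad G^\xi(x):=\sum_{\gamma:0\to x}w(\gamma)\,\xi(\gamma),
\]
where the sums run over self-avoiding walks of any length. Let $W_\infty(x)$ be the limit in Theorem~\ref{thm:weak} for walks started at $x$.

\begin{proposition}\label{prop:llt}
Let $d\ge5$ and $\sigma<\sigma_0$. Then
\[
\lim_{|x|\to\infty}\Big\|\frac{G^\xi(x)}{G(x)}-W_\infty(0)\,W_\infty(x)\Big\|_1=0 .
\]
\end{proposition}

The estimate behind these results concerns the walk without disorder. One of its consequences is the following, where $|\gamma\cap\gamma'|$ is the number of common vertices.

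\begin{theorem}\label{thm:eit}
Let $d\ge5$. There is $\varepsilon>0$ such that $\sup_n\bE_n^{\otimes2}\big[e^{\varepsilon|\gamma\cap\gamma'|}\big]<\infty$.
\end{theorem}

\begin{remark}
Our value of $\sigma_0$ is far from optimal. By \cite{La14b}, some restriction on $\sigma$ is necessary, at least in high dimensions. We do not prove that $W_n$ or the polymer measures converge almost surely.
\end{remark}

\subsection{Comparison to the literature}
For directed polymers the corresponding results are well developed. Diffusivity in transverse dimension at least three was proved by martingale methods in \cite{Bo89}, and in the whole weak disorder phase in \cite{CY06}. The factorisation of point-to-point partition functions is due to Sinai \cite{Si95}, see also \cite{Va06}. Junk and Lacoin \cite{JL26} recently extended it up to the critical temperature. In transverse dimension two, Gabriel \cite{Ga21} proved the factorisation in the subcritical intermediate disorder regime and derived an invariance principle from it. Our Section~\ref{sec:quenched} adapts his argument.

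Undirected walks in a weak random potential have been treated when a drift makes them ballistic, so that a renewal structure is available; see \cite{IV12} and the references there. For the self-avoiding walk without drift, the closest works known to us are \cite{La14a,La14b} and the paper of Chino and Sakai \cite{CS16}, who showed that the quenched critical point is deterministic and bounded it in terms of the annealed one.

Theorem~\ref{thm:eit} fails for simple random walks. For $d\ge5$, the probability that two infinite ranges share $t$ points is $\exp(-\Theta(t^{1-2/d}))$, because both walks can fill a common ball \cite{KMSS94,AS23}. Upper bounds which simply discard the self-avoidance constraint are thus insufficient. One has to show that the constraint makes dense configurations expensive.

\subsection{Background and outline of the proof}\label{sec:background}
We use the following known facts, all valid for $d\ge5$.

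\smallskip
(a) Hara and Slade \cite{HS92a,HS92b} proved the convergence of $X^{(n)}$ quoted above, the asymptotics $c_n\sim\mathsf A\mu^n$, and the bubble bound $\sum_{x\ne0}G(x)^2<1$ (their value for $d=5$ is $0.493$). The standard bubble bound on the susceptibility \cite[Section 1.5]{MS93} gives $\mathsf A\le\sum_xG(x)^2$. Hence
\begin{equation}\label{eq:cn}
c_n\sim\mathsf A\mu^n,\qquad 1\le\mathsf A<2 .
\end{equation}
The bound $\mathsf A<2$ is needed only in Section~\ref{sec:annealed}.

\smallskip
(b) Hara \cite{Ha08} proved that $G(x)$ is asymptotic to a positive constant times the $(2-d)$-th power of the Euclidean norm of $x$. With $\langle x\rangle:=\max(1,|x|)$, it follows that
\begin{equation}\label{eq:G}
c\langle x\rangle^{2-d}\le G(x)\le C\langle x\rangle^{2-d},\qquad \lim_{|x|\to\infty}\frac{G(x-y)}{G(x)}=1\quad\text{for each }y .
\end{equation}

(c) Let $G_z(x):=\sum_{\gamma:0\to x}z^{|\gamma|}$. Liu \cite{Li23} proved that $G_z(x)\le C\langle x\rangle^{2-d}e^{-c\,m(z)|x|}$ for $z<1/\mu$ close to $1/\mu$. Here the mass $m(z)$ is of order $(1-z\mu)^{1/2}$ by \cite{HS92a}. Let $G^{\le L}$ be the contribution to $G$ of the walks with at most $L$ steps. The choice $z=e^{-1/L}/\mu$ gives
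\begin{equation}\label{eq:short}
G^{\le L}(x)\le C\langle x\rangle^{2-d}e^{-c|x|/\sqrt L},\qquad L\ge1 .
\end{equation}

\smallskip
As in \cite{Ga21}, we work with the polynomial chaos expansion. For a finite set $B$ of edges, let $\bar\xi(B):=\prod_{e\in B}(\xi_e-1)$. These variables are orthogonal, $\|\bar\xi(B)\|_2^2=\sigma^{2|B|}$, and
\begin{equation}\label{eq:chaos}
\xi(\gamma)=\sum_B\bar\xi(B)\,\one_{\{B\subset\gamma\}} .
\end{equation}
The idea we take from \cite{Si95,Ga21} is the following. A term of order $k$ which connects two distant points contains one long jump. Removing this jump costs a power of $k$ and leaves two chains, one attached to each endpoint. If the chains are summable, then only the disorder near the endpoints matters. The factor produced near the origin then cancels against the normalisation of the polymer measure.

For a directed polymer, the points of a chain are ordered by time, and the chains form a geometric series. Here two walks can visit $k$ common points in different orders, and summing over these orders gives factorial growth. The growth comes from cubes of side $r$ which contain many more than $r^{d-4}$ jumps of length about $r$. This is also the threshold above which independent strands making these jumps would intersect each other many times. We show that self-avoidance removes the factorial above the threshold, using the container algorithm of Kleitman and Winston \cite{KW82}. We then pass to a hierarchical lattice by means of a random dyadic grid, a device from harmonic analysis \cite{NTV03}. There we sum over the scales by an induction modelled on the hierarchical renormalisation group \cite{BBS19}.

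\subsection{Structure of the article}
Section~\ref{sec:chaos} proves summability of the chains and Theorem~\ref{thm:eit}. Section~\ref{sec:annealed} shows that, without disorder, the beginning of the walk decouples from its large-scale shape and from its other end. Section~\ref{sec:quenched} contains the proofs of Theorems~\ref{thm:weak} and~\ref{thm:ivp} and of Proposition~\ref{prop:llt}. Two estimates on the two-point function are deferred to the appendix.

\subsection{Notation}
From now on $d\ge5$. All walks are self-avoiding, and we identify a walk with its set of vertices or of edges as the context requires. The norm $|\cdot|$ on $\Z^d$ is the supremum norm, and $\|\cdot\|_q$ is the norm of $L^q(\dP)$. The constants $c,C\in(0,\infty)$ depend only on $d$ and may change from line to line. Finally, $\bP^x(\gamma):=w(\gamma)/G(x)$ is the natural probability measure on walks from $0$ to $x$.

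\section{Summability of the chaos expansion}\label{sec:chaos}

For distinct points $x_0,\dots,x_k$, let $\Gamma(x_0,\dots,x_k)$ be the total $w$-weight of the walks from $x_0$ to $x_k$ which visit these points in this order. For $A\subset\Z^d\setminus\{0\}$ with $|A|=k$, set
\[
\Phi(A):=\sum_{(x_1,\dots,x_k)}\Gamma(0,x_1,\dots,x_k),
\]
where the sum runs over the $k!$ orderings of $A$, and $\Phi(\emptyset):=1$. Cutting a walk at its last visit to $A$ and using \eqref{eq:cn}, we find
\begin{equation}\label{eq:PnA}
\bP_n(A\subset\gamma)\le C\,\Phi(A)\qquad\text{for all }n .
\end{equation}
This section is devoted to the following bound.

\begin{proposition}\label{prop:sum}
There is $C_*=C_*(d)\ge1$ such that $\sum_{|A|=k}\Phi(A)^2\le C_*^k$ for all $k\ge0$.
\end{proposition}

\subsection{Crowded jumps are expensive}
A \emph{jump} is an ordered pair $(a,b)$ of distinct points. Its \emph{scale} is the number $r\in\{1,2,4,\dots\}$ with $r\le|a-b|<2r$. Define
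\[
h(r,N):=\frac{r^{2-d}}{\max(1,Nr^{4-d})}.
\]

\begin{lemma}\label{lem:repulsion}
Let $(a_i,b_i)_{i\le N}$ be jumps of scale $r$ whose starting points $a_i$ are distinct and lie in a cube of side $r$. Consider the families of walks $\gamma^i:a_i\to b_i$ whose sets of interior vertices are pairwise disjoint. The sum of $\prod_iw(\gamma^i)$ over these families is at most $(C\,h(r,N))^N$.
\end{lemma}

\begin{proof}
Put $K:=Nr^{4-d}$, so that $K\le N$ and $K\le r^4$. If $K$ is at most a constant $K_0$, the claim follows from \eqref{eq:G} by dropping the constraint. We assume $K>K_0$, with $K_0=K_0(d)$ large, and set
\begin{equation}\label{eq:param}
\lambda:=K^{1/(16d)},\qquad L:=\lceil r^2/\lambda^2\rceil,\qquad \rho:=r/\lambda^2\in[1,r/2].
\end{equation}
By monotone convergence we may restrict to walks of bounded length, so that the sets below are finite.

Let $\Omega_i$ be the set of pairs $v=(i,\gamma)$ with $\gamma:a_i\to b_i$, and let $\Omega:=\bigcup_i\Omega_i$. For $v=(i,\gamma)$ put
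\[
m(v):=r^{d-2}w(\gamma),\qquad T(v):=\{x\in\gamma:\ \rho<|x-a_i|\le r/2\}.
\]
Then $m(\Omega_i)\le C$. The set $T(v)$ consists of interior vertices of $\gamma$, and all these sets lie in one cube of side $3r$. Call $v$ \emph{good} if $|T(v)|\ge L/3$, and let $\Omega_{\rm bad}$ be the set of the remaining elements. Lemma~\ref{lem:strands} in the appendix gives
\begin{gather}
m(\Omega_{\rm bad})\le CNK^{-2},\label{eq:bad}\\
\sum_{v,v'\in\Omega}m(v)m(v')\,|T(v)\cap T(v')|^{33}\le CN^2r^{4-d}\lambda^{2(d-4)} .\label{eq:moment}
\end{gather}
Write $\mathcal N(v):=\{v'\in\Omega:T(v)\cap T(v')\neq\emptyset\}$. A good $v$ belongs to $\mathcal N(v)$.

\emph{Step 1: large sets contain many intersections.} Let $U$ be a set of good elements with $m(U)\ge NK^{-2}$. We claim that
\begin{equation}\label{eq:degree}
m(\mathcal N(v)\cap U)\ge\frac{\sqrt K}{N}\,m(U)\qquad\text{for some }v\in U .
\end{equation}
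For $q\ge0$, let $I_q$ be the sum of $m(v)m(v')|T(v)\cap T(v')|^q$ over the pairs $v,v'\in U$ with $v'\in\mathcal N(v)$. By the Cauchy--Schwarz inequality,
\[
I_1=\sum_xm\big(\{v\in U:x\in T(v)\}\big)^2\ge\frac{(m(U)L/3)^2}{(3r)^d}\ge c\,m(U)^2r^{4-d}\lambda^{-4}.
\]
Together with \eqref{eq:moment}, this gives $I_1/I_{33}\ge cK^{-4}\lambda^{4-2d}$. H\"older's inequality now yields
\[
I_0\ge I_1\,(I_1/I_{33})^{1/32}\ge c\,m(U)^2r^{4-d}K^{-1/8}\lambda^{-2d}=c\,m(U)^2\,\frac{K^{3/4}}{N}.
\]
Since $I_0=\sum_{v\in U}m(v)\,m(\mathcal N(v)\cap U)$ and $K_0$ is large, \eqref{eq:degree} follows.

\emph{Step 2: containers.} Fix a total order on $\Omega$. A family as in the statement is a set $I\subset\Omega$, with one element in each $\Omega_i$, whose sets $T(v)$ are pairwise disjoint. Start from $U=\Omega\setminus\Omega_{\rm bad}$ and $S=\emptyset$. As long as $m(U)\ge NK^{-2}$, take the first $v\in U$ which satisfies \eqref{eq:degree}, and proceed as follows.
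\begin{itemize}
\item If $v\notin I$, remove $v$ from $U$.
\item If $v\in I$, add $v$ to $S$ and remove $\mathcal N(v)$ from $U$.
\end{itemize}
A step of the second kind removes no element of $I$ other than $v$, and it multiplies $m(U)$ by at most $e^{-\sqrt K/N}$. Hence, at the end,
\[
|S|\le1+\frac N{\sqrt K}\log(CK^2)\le\frac N2,\qquad I\setminus S\subset U\cup\Omega_{\rm bad}.
\]
Running the procedure with $S$ in place of $I$ produces the same steps. The final set $U=U(S)$ is therefore determined by $S$.

There are at most $2^N$ choices for the set $J$ of indices occurring in $S$. Given $J$, the sum of $\prod_{v\in S}m(v)$ over $S$ is at most $C^N$. Given $S$, we use \eqref{eq:bad} and the inequality of arithmetic and geometric means to bound the sum over the remaining walks by
\[
\prod_{i\notin J}m\big((U(S)\cup\Omega_{\rm bad})\cap\Omega_i\big)\le\Big(\frac{CNK^{-2}}{N-|J|}\Big)^{N-|J|}\le C^NK^{-N}.
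\]
Multiplying by $r^{(2-d)N}$ completes the proof.
\end{proof}

\subsection{Reduction to a hierarchical lattice}
Choose random vectors $u_j$, uniform on $\{0,\dots,2^j-1\}^d$, such that $u_{j+1}\equiv u_j$ modulo $2^j$. The \emph{cells} of side $2^j$ are the translates of $\{0,\dots,2^j-1\}^d$ by $u_j+2^j\Z^d$. They form nested partitions, and almost surely the cells containing the origin exhaust $\Z^d$. We write $E_{\rm grid}$ for the expectation over this grid and $R_Q$ for the side of a cell $Q$.

The \emph{top cell} of a jump is the smallest cell which contains both of its points. Given a finite collection of jumps, let $M_Q$ be the number of them with top cell $Q$. We assign to the collection the weight
\begin{equation}\label{eq:H}
H:=\prod_{Q:\,M_Q\ge1}\Big(\tfrac18\,h(R_Q,M_Q)\Big)^{M_Q}.
\end{equation}
Let $H(x_0,\dots,x_k)$ be the weight of the jumps $(x_{i-1},x_i)$, $1\le i\le k$.

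\begin{lemma}\label{lem:grid}
For all distinct $x_0,\dots,x_k$, we have $\Gamma(x_0,\dots,x_k)\le C^kE_{\rm grid}[H(x_0,\dots,x_k)]$.
\end{lemma}

\begin{proof}
Fix the grid. Let $r_i$ be the scale of the $i$-th jump and $R_i\ge2r_i$ the side of its top cell. Let $N_i$ be the number of jumps of scale $r_i$ which start in the same cell of side $r_i$ as the $i$-th one. Cut the walk at the points $x_i$, and keep the avoidance constraint only between pieces with the same scale and the same starting cell. Lemma~\ref{lem:repulsion} gives
\begin{equation}\label{eq:Gammah}
\Gamma(x_0,\dots,x_k)\le C^k\prod_{i=1}^kh(r_i,N_i).
\end{equation}
Consider a cell $Q$ with $R:=R_Q$ and $M:=M_Q\ge1$. In the next two displays, $i$ ranges over the jumps with top cell $Q$. Since $Q$ contains $2^{dl}$ cells of side $2^{-l}R$,
\[
\sum_i\frac{(r_i/R)^{d+1}}{N_i}\le\sum_{l\ge1}2^{dl}2^{-(d+1)l}=1 .
\]
Comparing arithmetic and geometric means, we get $M^M\le\prod_iN_i(R/r_i)^{d+1}$. Therefore
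\[
\max(1,MR^{4-d})^M\le\prod_i\max(1,N_ir_i^{4-d})\,(R/r_i)^{d+1}.
\]
Inserting this into \eqref{eq:Gammah}, we obtain for every realisation of the grid
\[
\Gamma(x_0,\dots,x_k)\le C^kH(x_0,\dots,x_k)\prod_{i=1}^k(R_i/r_i)^{2d-1}.
\]
For dyadic $R$, the probability that $R_i>R$ is at most $2dr_i/R$. Hence $E_{\rm grid}[\log(R_i/r_i)]\le C$. We take logarithms, average over the grid and apply Jensen's inequality.
\end{proof}

\subsection{Summing over the scales}
Fix the grid. A \emph{configuration} on a finite nonempty set $A$ is a partition of $A$ into nonempty sequences. The entries of each sequence are ordered, but the collection of sequences is not. Its jumps are the pairs of consecutive entries. Let $f(A,e)$ be the sum of the weights \eqref{eq:H} over the configurations with $e$ sequences.

\begin{lemma}\label{lem:hier}
There is $\varepsilon=\varepsilon(d)>0$ such that, for every cell $Q$,
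\[
\sum_{\emptyset\ne A\subset Q}\varepsilon^{|A|}f(A,1)^2\le R_Q^{\,d}.
\]
\end{lemma}

\begin{proof}
For $s\ge0$ and a cell $Q$ of side $R=2^j$, define the polynomials
\[
v_A(s):=\sum_{e\ge1}f(A,e)\,s^{2(e-1)},\qquad Y_j(s):=\sum_{\emptyset\ne A\subset Q}\varepsilon^{|A|}v_A(s)^2 .
\]
Put $\Psi_R(s):=s^4(1+Rs)$ and $\varphi(y):=\int_0^1e^{\tau y}\,d\tau=(e^y-1)/y$. We prove by induction on $j$ that
\begin{equation}\label{eq:ind}
Y_j(s)\le g_jR^d(1+Rs)\,\varphi\big(g_jR^d\Psi_R(s)\big)\qquad\text{for }0\le s\le1/R,
\end{equation}
with constants $g_j\le C\varepsilon$. The lemma is the case $s=0$. For $s>0$, \eqref{eq:ind} is equivalent to $1+s^4Y_j(s)\le\exp(g_jR^d\Psi_R(s))$. Since $Y_0=\varepsilon$, we can take $g_0=\varepsilon$. Now let $j\ge1$, $r:=R/2$ and $g:=g_{j-1}$.

\emph{Step 1: no jump has top cell $Q$.} Define $\tilde v_A$ and $\tilde Y$ like $v_A$ and $Y_j$, but using only the configurations with $M_Q=0$. Such a configuration splits over the $2^d$ subcells of side $r$. Thus $1+s^4\tilde Y(s)=(1+s^4Y_{j-1}(s))^{2^d}$, and the induction hypothesis gives
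\begin{equation}\label{eq:tilde}
\tilde Y(s)\le gR^d(1+rs)\,\varphi\big(gR^d\Psi_r(s)\big)\qquad\text{for }0\le s\le2/R .
\end{equation}

\emph{Step 2: adding the jumps with top cell $Q$.} A configuration with $M_Q=M$ arises from one with $M_Q=0$, having $E$ sequences say, by concatenating these into $E-M\ge1$ sequences. The number of ways to do so is at most the Lah number
\[
\binom{E-1}{M}\binom EM M!\le2^M\binom{E-1}M^2M!\,,
\]
where we used $E/(E-M)\le M+1\le2^M$. For $M\ge1$, set
\[
K_M:=\min(1,MR^{4-d}),\qquad t_M:=K_M^{2/5}/R .
\]
Then $M!\,h(R,M)^M\le(K_MR^{-2})^M$, and the binomial theorem gives
\[
\binom{E-1}M^2s^{2(E-1-M)}\le t_M^{-2M}(s+t_M)^{2(E-1)} .
\]
Combining these bounds, we get
\begin{equation}\label{eq:rec}
v_A(s)\le\tilde v_A(s)+\sum_{M\ge1}\Big(\tfrac14K_M^{1/5}\Big)^M\,\tilde v_A(s+t_M).
\end{equation}

\emph{Step 3: closing the induction.} Let $0\le s\le1/R$ and $t=t_M\le1/R$. On $[0,2/R]$ we have $\Psi_r'(y)\le9y^3$. Hence, by Young's inequality,
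\begin{align*}
\Psi_r(s+t)-\Psi_R(s)&\le-\tfrac12Rs^5+36(ts^3+t^4)\\
&\le C\big(t^{5/2}R^{-3/2}+t^4\big)\le C_0K_MR^{-4}\le C_0MR^{-d},
\end{align*}
with an absolute constant $C_0$. Also $1+r(s+t)\le2(1+Rs)$, and $\varphi(y+z)\le e^z\varphi(y)$ for $z\ge0$. Let $\Theta$ be the right-hand side of \eqref{eq:ind} with $g$ in place of $g_j$. Then \eqref{eq:tilde} shows that
\[
\tilde Y(s)\le\Theta,\qquad\tilde Y(s+t_M)\le2e^{C_0gM}\Theta .
\]
Suppose that $C_0g\le1$. We apply Minkowski's inequality to \eqref{eq:rec}. Since $e^{1/2}/4<1/2$ and $K_M^{M/5}\le(MR^{4-d})^{1/5}\le(M/R)^{1/5}$,
\[
Y_j(s)^{1/2}\le\Theta^{1/2}\Big(1+\sqrt2\sum_{M\ge1}2^{-M}(M/R)^{1/5}\Big)\le\Theta^{1/2}\big(1+C_12^{-j/5}\big).
\]
As $\varphi$ is increasing, \eqref{eq:ind} holds with $g_j:=g_{j-1}(1+C_12^{-j/5})^2$. The product of these factors over $j$ converges. For small $\varepsilon$ we therefore have $g_j\le\min(1,1/C_0)$ for all $j$, which closes the induction.
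\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
Let $k\ge1$ and $|A|=k$. By Lemma~\ref{lem:grid} and Jensen's inequality,
\[
\Phi(A)^2\le C^kE_{\rm grid}\big[f(A\cup\{0\},1)^2\big].
\]
Fix the grid and a cell $Q\ni0$. The function $f$ is invariant under the permutations of $Q$ which preserve the tree of its subcells, and these act transitively on $Q$. So Lemma~\ref{lem:hier} gives
\[
\sum_{\substack{0\in A'\subset Q\\|A'|=k+1}}f(A',1)^2=\frac{k+1}{R_Q^{\,d}}\sum_{\substack{A'\subset Q\\|A'|=k+1}}f(A',1)^2\le(k+1)\,\varepsilon^{-(k+1)} .
\]
It remains to let $Q$ increase to $\Z^d$ and to average over the grid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eit}]
For $0<t<1/C_*$, \eqref{eq:PnA} and Proposition~\ref{prop:sum} give
\[
\bE_n^{\otimes2}\big[(1+t)^{|\gamma\cap\gamma'|-1}\big]=\sum_{A\not\ni0}t^{|A|}\,\bP_n(A\subset\gamma)^2\le\frac{C}{1-tC_*}.\qedhere
\]
\end{proof}

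\section{The annealed polymer measure}\label{sec:annealed}

Since $\dE[\xi(\gamma)]=1$, averaging the weights over the environment returns the measures $\bP_n$ and $\bP^x$. We need the limits of the individual chaos coefficients under these measures.

\begin{proposition}\label{prop:annealed}
There is a probability measure $\bP_\infty$ on infinite walks from the origin with the following properties. For all finite sets of edges $B,B'$ and all bounded continuous $F:C([0,1],\R^d)\to\R$,
\begin{align}
\lim_{n\to\infty}\bE_n\big[F(X^{(n)})\one_{\{B\subset\gamma\}}\big]&=\bP_\infty(B\subset\gamma)\,\bE[F(\mathsf B)],\label{eq:mixF}\\
\lim_{|x|\to\infty}\bP^x(B\subset\gamma,\ x+B'\subset\gamma)&=\bP_\infty(B\subset\gamma)\,\bP_\infty(B'\subset\gamma).\label{eq:mixx}
\end{align}
\end{proposition}

The measure $\bP_\infty$ is the infinite self-avoiding walk of \cite{Law89,HS92a}. Related mixing properties were obtained by Markering \cite{Ma24} with a coupling. We give a direct proof based on \eqref{eq:cn}.

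For a finite walk $\eta$ from $0$ to $y$, let $[\eta]$ be the set of walks which begin with $\eta$. Let $\mathcal C_\eta$ be the set of walks $\gamma$ from the origin such that $y+\gamma$ meets $\eta$ only at $y$.

\begin{lemma}\label{lem:contraction}
Let $\mathcal M$ be a set of signed measures on infinite walks from the origin, with total mass zero and uniformly bounded total variation. Suppose that for every $\nu\in\mathcal M$ and every $\eta$ there is $\nu'\in\mathcal M$ with $\nu([\eta])=\mu^{-|\eta|}\nu'(\mathcal C_\eta)$. Then every element of $\mathcal M$ is zero.
\end{lemma}

\begin{proof}
Let $b$ be the supremum of the total variations. Since $\nu'$ has mass zero, $|\nu'(\mathcal C_\eta)|\le b/2$. Thus $\sum_{\eta\in\mathcal S_\ell}|\nu([\eta])|\le c_\ell\mu^{-\ell}b/2$. As $\ell\to\infty$, the left-hand side tends to the total variation of $\nu$. Hence $b\le\mathsf Ab/2$, and $\mathsf A<2$ forces $b=0$.
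\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:annealed}]
A \emph{local limit} of a sequence of signed measures on walks is a measure on infinite walks obtained as a subsequential limit on all the sets $[\eta]$. For the sequences below, every subsequence has a local limit, by diagonal extraction and Kolmogorov's extension theorem.

Let $\Lambda$ be a finite set. By \eqref{eq:cn} and \eqref{eq:G}, under $\bP_n$ for any $n$ and under $\bP^x$ for large $|x|$,
\begin{equation}\label{eq:transient}
\text{Prob}\big(\gamma\text{ visits }\Lambda\text{ after time }m\big)\le C\sum_{y\in\Lambda}\big(G(y)-G^{\le m}(y)\big).
\end{equation}
The right-hand side tends to zero as $m\to\infty$, and the bound passes to local limits. Local convergence therefore extends to all events determined by the part of $\gamma$ in a finite box, such as $\mathcal C_\eta$ and $\{B\subset\gamma\}$.

\emph{Step 1: the measure $\bP_\infty$.} For $\eta\in\mathcal S_\ell$ we have
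\[
\bP_n([\eta])=\frac{c_{n-\ell}}{c_n}\,\bP_{n-\ell}(\mathcal C_\eta),\qquad\frac{c_{n-\ell}}{c_n}\to\mu^{-\ell}.
\]
So Lemma~\ref{lem:contraction} applies to the set of local limits of $\bP_n-\bP_{n'}$ as $n,n'\to\infty$. Consequently $\bP_n$ has a unique local limit $\bP_\infty$, and $\bP_\infty([\eta])=\mu^{-\ell}\bP_\infty(\mathcal C_\eta)$.

\emph{Step 2: proof of \eqref{eq:mixF}.} Let $\nu_n$ have density $F(X^{(n)})-\bE[F(\mathsf B)]$ with respect to $\bP_n$. Its mass tends to zero by the theorem of Hara and Slade. For fixed $\ell$, the rescaled path of $\gamma$ and that of its last $n-\ell$ steps, translated to the origin, are at uniform distance $O(n^{-1/2})$. By tightness and the continuity of $F$,
\[
\nu_n([\eta])=\mu^{-\ell}\nu_{n-\ell}(\mathcal C_\eta)+o(1).
\]
Lemma~\ref{lem:contraction} shows that all local limits of $\nu_n$ vanish. This proves \eqref{eq:mixF}.

\emph{Step 3: proof of \eqref{eq:mixx}.} Fix a finite walk $\zeta$ from the origin. Let $\mathcal E_\zeta$ be the event that $\gamma$, reversed and translated to start at the origin, begins with $\zeta$. If $\eta\in\mathcal S_\ell$ ends at $y$ and $|x|$ is large, then
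\[
\bP^x([\eta]\cap\mathcal E_\zeta)=\mu^{-\ell}\,\frac{G(x-y)}{G(x)}\,\bP^{x-y}(\mathcal C_\eta\cap\mathcal E_\zeta).
\]
By \eqref{eq:G} and Step 1, the local limits of
\[
\bP^x(\,\cdot\cap\mathcal E_\zeta)-\bP_\infty([\zeta])\,\bP_\infty,\qquad|x|\to\infty,
\]
satisfy the identity required in Lemma~\ref{lem:contraction}. When $\zeta$ has no steps, they have mass zero, so $\bP^x$ converges locally to $\bP_\infty$. Reversing the walk, we deduce that $\bP^x(\mathcal E_\zeta)\to\bP_\infty([\zeta])$ for every $\zeta$. The local limits thus have mass zero for every $\zeta$, and the lemma gives
\[
\bP^x([\eta]\cap\mathcal E_\zeta)\to\bP_\infty([\eta])\,\bP_\infty([\zeta]).
\]
Applying \eqref{eq:transient} at both ends of the walk yields \eqref{eq:mixx}.
\end{proof}

\section{The quenched polymer measure}\label{sec:quenched}

We set $\sigma_0:=(2^{d+1}C_*)^{-1}$ and assume $\sigma<\sigma_0$ throughout this section. Let $V(B)$ be the set of vertices of an edge set $B$. We will use the following count for $O=\{0\}$ and for $O=\{0,x\}$. If $V(B)\setminus O=A$, then $|B|\ge|A|/2$, and there are at most $2^{d(|A|+2)}$ such sets $B$. Hence
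\begin{equation}\label{eq:edges}
\sum_{B:\,V(B)\setminus O=A}\sigma^{2|B|}\le4^d\,(2^d\sigma)^{|A|}.
\end{equation}

\subsection{The partition function}
We first show that, in the limit, the environment contributes the same factor to every macroscopic observable.

\begin{proposition}\label{prop:factor}
The series $W_\infty:=\sum_B\bP_\infty(B\subset\gamma)\,\bar\xi(B)$ converges in $L^2(\dP)$. For every bounded continuous $F$,
\[
\lim_{n\to\infty}\big\|\bE_n\big[\xi(\gamma)F(X^{(n)})\big]-W_\infty\,\bE[F(\mathsf B)]\big\|_2=0 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:chaos}, the coefficient of $\bar\xi(B)$ in $\bE_n[\xi(\gamma)F(X^{(n)})]$ is $\bE_n[F(X^{(n)})\one_{\{B\subset\gamma\}}]$. It converges by \eqref{eq:mixF}. By \eqref{eq:PnA}, its modulus is at most $C\sup|F|\cdot\Phi(V(B)\setminus\{0\})$. Moreover, \eqref{eq:edges} and Proposition~\ref{prop:sum} give
\[
\sum_B\sigma^{2|B|}\,\Phi\big(V(B)\setminus\{0\}\big)^2\le4^d\sum_{k\ge0}(2^d\sigma C_*)^k<\infty .
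\]
Both claims follow from orthogonality and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Taking $F=1$ shows that $W_n\to W_\infty$ in $L^2(\dP)$. In particular $\dE[W_\infty]=1$. If the cluster of the origin is finite, then $Z_n=0$ for large $n$, and so $W_\infty=0$.

For the converse, ergodicity implies that almost surely $W_\infty(x)>0$ for some $x$. This vertex lies in an infinite open cluster, and the infinite cluster is unique \cite{BK89}. It is therefore enough to fix a deterministic walk $\pi$ from $0$ to $x$ and to show that $W_\infty(x)=0$ almost surely on
\[
\mathcal D:=\{\pi\text{ is open},\ W_\infty(0)=0\}.
\]
Let $Z_n(x)$ be the partition function of walks from $x$. Let $Z_n^m(x)$ be the contribution of those which do not visit $\pi$ after time $m$. By \eqref{eq:transient},
\[
\delta_m:=\sup_n\dE[Z_n(x)-Z^m_n(x)]/c_n\to0\qquad\text{as }m\to\infty .
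\]
Given a walk $\gamma$ counted by $Z_n^m(x)$, with $n>m$, follow $\pi$ from $0$ until it first meets $\gamma$, and then follow $\gamma$ to its end. The result is self-avoiding, and its length differs from $n$ by at most $m+|\pi|$. The number of preimages of a walk under this map is bounded independently of $n$. The map adds only edges of $\pi$, and removes only edges within distance $m$ of $x$. So, when $\pi$ is open, there is a finite random constant $C_m(\xi)$ such that for all large $n$
\[
Z_n^m(x)\le C_m(\xi)\sum_{|j|\le m+|\pi|}Z_{n+j}.
\]
By \eqref{eq:cn}, it follows that $Z_n^m(x)/c_n\to0$ in probability on $\mathcal D$. Fatou's lemma gives $\dE[W_\infty(x)\one_{\mathcal D}]\le\delta_m$ for every $m$, as required.

Finally, Markov's inequality and the Borel--Cantelli lemma give $\limsup_nZ_n^{1/n}\le\mu$ almost surely. Along a subsequence $W_n\to W_\infty$ almost surely, which gives the opposite inequality on $\{W_\infty>0\}$.
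\end{proof}

\subsection{The invariance principle}

\begin{proof}[Proof of Theorem~\ref{thm:ivp}]
The event $\{0\leftrightarrow\infty\}$ has positive probability, and $W_\infty>0$ almost surely on it. For each bounded continuous $F$, Proposition~\ref{prop:factor} therefore gives
\[
\bE_n^\xi\big[F(X^{(n)})\big]=\frac{\bE_n[\xi(\gamma)F(X^{(n)})]}{W_n}\longrightarrow\bE[F(\mathsf B)]
\]
in $\dP(\,\cdot\mid0\leftrightarrow\infty)$-probability. We pass from single test functions to measures as in \cite[Section 4.2]{Ga21}. Weak convergence on $C([0,1],\R^d)$ is determined by a countable family of bounded continuous functions. Every subsequence has a further subsequence along which the convergence above holds almost surely for this whole family. Along it the polymer laws converge weakly, almost surely, which proves the theorem.
\end{proof}

\subsection{Local limit theorem for the two-point function}
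The next lemma is the counterpart of the long-jump estimate in \cite[Section 2.2]{Ga21}. Write $\Lambda_b:=\{y\in\Z^d:|y|\le b\}$. Let $\mathcal B(b,x)$ be the collection of finite edge sets with all vertices in $\Lambda_b\cup(x+\Lambda_b)$.

\begin{lemma}\label{lem:jump}
We have
\[
\lim_{b\to\infty}\ \sup_{x\ne0}\ \sum_{B\notin\mathcal B(b,x)}\sigma^{2|B|}\,\bP^x(B\subset\gamma)^2=0 .
\]
\end{lemma}

\begin{proof}
Let $A$ be a set of $k$ points, none equal to $0$ or $x$. A walk from $0$ to $x$ through $A$ makes $k+1$ jumps between successive points of $A\cup\{0,x\}$. One of them has length at least $|x|/(k+1)$. By \eqref{eq:G}, the total weight of the walks making this jump is at most $C(k+1)^{d-2}G(x)$. Drop the avoidance constraint between this piece, the part before it and the part after it, and reverse the last part. This gives
\[
\bP^x(A\subset\gamma)\le C(k+1)^{d-2}\sum_{A=A_1\sqcup A_2}\Phi(A_1)\,\Phi(A_2-x).
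\]
If $A\not\subset\Lambda_b\cup(x+\Lambda_b)$, then $A_1\not\subset\Lambda_b$ or $A_2-x\not\subset\Lambda_b$. We apply the Cauchy--Schwarz inequality to the $2^k$ splittings and use \eqref{eq:edges}. The sum in the lemma is then at most
\[
C\sum_{\substack{A_1,A_2\subset\Z^d\setminus\{0\}\\A_1\cup A_2\not\subset\Lambda_b}}(1+|A_1|+|A_2|)^{2d-4}\,(2^{d+1}\sigma)^{|A_1|+|A_2|}\,\Phi(A_1)^2\,\Phi(A_2)^2 .
\]
This does not depend on $x$. By Proposition~\ref{prop:sum} and the choice of $\sigma_0$, it is the tail of a convergent series.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:llt}]
Apply \eqref{eq:chaos} to the walks of length at most $n$, and let $n\to\infty$. By Lemma~\ref{lem:jump} and monotone convergence,
\[
\frac{G^\xi(x)}{G(x)}=\sum_B\bP^x(B\subset\gamma)\,\bar\xi(B)\qquad\text{in }L^2(\dP).
\]
Let $W^{(b)}(0)$ be the part of the series $W_\infty$ with $V(B)\subset\Lambda_b$, and let $W^{(b)}(x)$ be its translate. For $|x|\ge2b+2$, each $B\in\mathcal B(b,x)$ is the disjoint union of an edge set in $\Lambda_b$ and one in $x+\Lambda_b$. The number of these sets does not depend on $x$. So \eqref{eq:mixx} and Lemma~\ref{lem:jump} imply
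\[
\lim_{b\to\infty}\limsup_{|x|\to\infty}\Big\|\frac{G^\xi(x)}{G(x)}-W^{(b)}(0)\,W^{(b)}(x)\Big\|_2=0 .
\]
By the Cauchy--Schwarz inequality,
\[
\big\|W^{(b)}(0)W^{(b)}(x)-W_\infty(0)W_\infty(x)\big\|_1\le2\|W_\infty\|_2\,\big\|W_\infty-W^{(b)}(0)\big\|_2 .
\]
The right-hand side tends to zero as $b\to\infty$.
\end{proof}

\appendix
\section{Estimates for a single jump}

We keep the notation of the proof of Lemma~\ref{lem:repulsion}, in particular \eqref{eq:param}. Throughout, we use that the total weight of the walks from $a$ to $b$ visiting $x_1,\dots,x_q$ in this order, with repetitions allowed, is at most $G(x_1-a)G(x_2-x_1)\cdots G(b-x_q)$.

\begin{lemma}\label{lem:strands}
The bounds \eqref{eq:bad} and \eqref{eq:moment} hold.
\end{lemma}

\begin{proof}
Fix $i$ and write $a=a_i$, $b=b_i$. If $(i,\gamma)$ is not good, then one of the following three cases occurs.

(i) The walk has fewer than $L$ steps. By \eqref{eq:short}, these walks have $m$-mass at most $Ce^{-c\lambda}$.

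(ii) At least $L/3$ of the points $\gamma_1,\dots,\gamma_L$ are at distance more than $r/2$ from $a$. By Markov's inequality and \eqref{eq:short}, these walks have $m$-mass at most
\[
\frac{3r^{d-2}}L\sum_{|y-a|>r/2}G^{\le L}(y-a)\,G(b-y)\le\frac CL\sum_{|y-a|>r/2}e^{-c\lambda|y-a|/r}\langle b-y\rangle^{2-d}\le C\lambda^2e^{-c\lambda}.
\]

(iii) The number $n(\gamma)$ of vertices within distance $\rho$ of $a$ is at least $L/3$. These vertices are at distance at least $r/2$ from $b$, and $\sup_y\sum_{|x-a|\le\rho}G(x-y)\le C\rho^2$. Hence the integral of $n(\gamma)^q$ over $\Omega_i$ with respect to $m$ is at most $C\,q!\,(C\rho^2)^q$. With $q=16d$, these walks have $m$-mass at most $C(\rho^2/L)^{q}\le C\lambda^{-32d}=CK^{-2}$.

Since $\lambda$ is a positive power of $K$, summing the three bounds over $i$ proves \eqref{eq:bad}.

For \eqref{eq:moment}, let $q=33$. For $\mathbf x\in(\Z^d)^q$, let $p_i(\mathbf x)$ be the $m$-mass of the $v\in\Omega_i$ such that $T(v)$ contains every entry of $\mathbf x$. The left-hand side of \eqref{eq:moment} equals $\|\sum_ip_i\|_{\ell^2}^2$. All points of $T(v)$ are at distance at least $r/2$ from $b_i$. Summing over the order $\tau$ of the visits, we get
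\[
p_i(\mathbf x)\le C\sum_\tau\one_{\{|x_{\tau(1)}-a_i|>\rho\}}\,G(x_{\tau(1)}-a_i)\prod_{l=2}^qG(x_{\tau(l)}-x_{\tau(l-1)}).
\]
As $d\ge5$, \eqref{eq:G} gives $\sum_yG(y)^2<\infty$ and $\sum_{|y|>\rho}G(y)^2\le C\rho^{4-d}$. Therefore $\|p_i\|_{\ell^2}^2\le C\rho^{4-d}=Cr^{4-d}\lambda^{2(d-4)}$, and the triangle inequality proves \eqref{eq:moment}.
\end{proof}

\end{document}
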